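\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EM}{\mathbf{E}_0}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\w}{\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Simple zeros of $\GL(2)$ $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a cuspidal automorphic representation of $\GL_2$ over any number field,
we show that at least three fifths of its unramified twists have a positive
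proportion of simple zeros in a short interval $[T,T+T^{1-\delta}]$. Over
$\Q$ no twist is needed. We also obtain a positive proportion of simple zeros
for the Dirichlet twists of a cusp form on $\GL_4$.
\end{abstract}

\maketitle

\section{Introduction}
Booker, Cho and Kim \cite{BCK}, building on \cite{CG,Booker}, proved that
$\Lambda(s,\pi)$ has infinitely many simple zeros for every cuspidal
automorphic representation $\pi$ of $\GL_2(\A_\Q)$. Here we obtain a positive
proportion of simple zeros, in short intervals, and in a form that holds over
every number field.

Let $K$ be a number field of degree $d$. The analogues over $K$ of the
characters $|\cdot|^{it}$ are the unitary id\`ele class characters $\w$ that are
unramified at all finite places. For $v\mid\infty$ write
$\w_v(x)=(x/|x|)^{m_v}|x|_v^{it_v}$. Twisting by $|\cdot|^{it}$ only translates
the zeros, so we normalize $\w$ by $\sum_v[K_v:\R]t_v=0$. Let $\Omega(H)$ be
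the set of these characters with $|t_v|\le H$ for all $v\mid\infty$ and
$|m_v|\le H$ for all complex $v$. It has $\asymp_KH^{d-1}$ elements, and it is
trivial when $K=\Q$. Let $N^s(T,H;\pi)$ be the number of simple zeros of
$\Lambda(s,\pi)$ with imaginary part in $[T,T+H]$.

\begin{Thm}\label{thm:main}
There are absolute constants $c,\delta>0$ with the following property. Let
$\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A_K)$, let
$T$ be sufficiently large in terms of $\pi$, and let
$T^{1-\delta}\le H\le T/2$. Then
$$
N^s(T,H;\pi\otimes\w)\ge c\,dH\log T
$$
for at least $\frac35$ of the characters $\w\in\Omega(H)$. In particular, if
$K=\Q$ then $N^s(T,H;\pi)\ge cH\log T$.
\end{Thm}

Each of these $L$-functions has degree $2d$ over $\Q$ and has
$\asymp dH\log T$ zeros in the interval, so the order of magnitude is best
possible. The earlier results known to us are for $K=\Q$. For holomorphic
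newforms, following work of Booker, Milinovich and Ng \cite{BMN}, de Faveri
\cite{dF} found $\Omega(T^{2/27-\eps})$ simple zeros up to height $T$, and
$\Omega(T^{1/5-\eps})$ at level $1$. Pearce-Crump \cite{PC} raised $2/27$ to
$4/35$. Assuming the Riemann hypothesis, Milinovich and Ng \cite{MN} found
$\gg T(\log T)^{-\eps}$. Levinson's method gives critical zeros in degree $2$
\cite{AT} but has not produced simple ones. The pair correlation method, made
unconditional for degree $1$ in \cite{AF}, gives in degree $2$ a bound for the
mean multiplicity that exceeds $2$.

Our proof uses only the Euler product, the functional equation, standard facts
about the coefficients at prime powers, and a large sieve inequality. It
therefore also applies to the following family. Dirichlet twists have been
studied by Levinson's method in degrees up to $3$ \cite{CIS,CKLT}.

\begin{Thm}\label{thm:GL4}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_4(\A_\Q)$.
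There are $c,T>0$, depending on $\pi$, such that for all large $Q$ at least
$cQ^2$ primitive Dirichlet characters $\w$ of conductor at most $Q$ satisfy
$N^s(T,T;\pi\otimes\w)\ge c\log Q$.
\end{Thm}

Both theorems are unconditional. We do not show that the simple zeros lie on
the critical line, and the constants, which we do not compute, are very small.
One would like to treat each individual $L$-function of degree greater than
$2$, such as $\Lambda(s,\pi)$ itself when $K\ne\Q$. We have not been able to do
this.

As in \cite{CG,Booker,BCK}, the starting point is that $L'^2/L$ has poles
exactly at the simple zeros of $L$. Those papers go on to study additive
twists, whereas we compare mean squares. Rescale the variable so that
$\ell=L'/L$ has real part $-1$ on the critical line. If there are no simple
zeros, then
$$
\Phi=L\,\ell(\ell+2)\quad\text{and}\quad F=L\,(\ell+2)^2
$$
are holomorphic and have the same modulus on the line. Since $\Phi$ satisfies
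the functional equation of $L$, its mean square should be twice that of its
Dirichlet series cut off at the square root of the conductor. However, a short
initial segment of the series for $F$ already has a larger mean square than
this.

The difficulty is that the last terms before the cutoff are beyond the reach of
the large sieve. We bound them only crudely, by showing that if they are too
large then they create simple zeros on their own. This suffices because the mean
square is carried by rare points at which the Euler product is larger still.

\subsection{Overview}
Let $\pi$ be as in either theorem, with Dirichlet coefficients $\lambda(\n)$.
Let $Y$ be a large absolute constant, put $\theta=1/Y$, and let $X$ be large in
terms of $\pi$ and $Y$. Let $\w$ be a random element of a finite set of unitary
Hecke characters for which
$L(s,\pi\otimes\w)=\sum\lambda(\n)\w(\n)\N\n^{-s}$. Independently, let $t$ have
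density $H^{-1}w((t-T)/H)$, where $H\ge100Y$ and $w$ is a fixed smooth
probability density supported in $[\frac14,\frac34]$. Put
$$
\xi(\n)=\w(\n)\N\n^{-it},\qquad k_\n=\frac{\log\N\n}{\log X}.
$$
We call $k_\n$ the \emph{frequency} of $\n$. A \emph{polynomial of length
$\alpha$} is a sum $\sum_{k_\n\le\alpha}u_\n\xi(\n)e^{-k_\n z}$ with non-random
$u_\n$. We write $\E$ for the expectation over $(\w,t)$. We write $\EM$ for the
expectation in the model where $\xi$ is completely multiplicative and the
$\xi(\p)$ are independent and uniform on the unit circle. Define $\gamma_\w$ by
$L(s,\pi\otimes\w)=\gamma_\w(s)\overline{L(1-\bar s,\pi\otimes\w)}$. We assume:
\begin{itemize}
\item[(H1)] In the rectangle $|\Re s-\frac12|\le20Y$, $T\le\Im s\le T+H$, the
function $\gamma_\w$ is holomorphic and non-zero,
$|\gamma_\w'/\gamma_\w+2\log X|\le\theta\log X$, and
$|L(s,\pi\otimes\w)|\le X^2$ when $\Re s\ge\frac12$.
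\item[(H2)] For some $B\in[1,2]$, we have $\E|g(0)|^2\le B\,\EM|g(0)|^2$ for all
polynomials $g$ of length $1-\theta$.
\end{itemize}

We use the variable $z$ given by $s=\frac12+it+z/\log X$, and write $L(z)$ and
$\gamma(z)$ for $L(s,\pi\otimes\w)$ and $\gamma_\w(s)$. With the notation
$\tilde g(z)=\overline{g(-\bar z)}$, the functional equation reads
$L=\gamma\tilde L$, and $\gamma\tilde\gamma=1$. Let $P(z)$ be the product of
the Euler factors of $L(z)$ at the primes with $k_\p\le\theta$, and set
$$
Z=L/P,\qquad\ell=Z'/Z,\qquad F=Z(\ell+2)^2.
$$
Fix an even function $\psi$ with $0\le\psi\le1$, equal to $1$ on $[0,0.48]$ and
to $0$ on $[0.49,\infty)$, such that
\begin{equation}\label{eq:phi}
\psi(k)=\int_\R\phi(v)e^{-ikv}\,dv,\qquad
\phi(v)\ll\exp\bigl(\tfrac12|\Im v|-|\Re v|^{3/4}\bigr),
\end{equation}
with $\phi$ entire. Any such cutoff of Gevrey class $5/4$ will do. Let $A(z)$ be
the polynomial obtained by inserting the weights $\psi(k_\n)$ in the Dirichlet
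series of $F$. Finally, put
$$
\mathcal M=\frac1{2Y}\int_{-Y}^Y|A(ix)|^2\,dx,\qquad
\mathcal B=\bigl\{\w:N^s(T,H;\pi\otimes\w)<Y^{-2}H\log X\bigr\}.
$$

\begin{Prop}\label{prop:main}
If $Y$ is a sufficiently large absolute constant, then the following hold for
large $X$.
\begin{enumerate}
\item[(i)] We have $\EM|A(0)|^2\asymp Y$, $\EM|A(0)|^4\ll_Y1$ and
$$
\lim_{x\to\infty}\limsup_{X\to\infty}
\bigl|\EM|A(0)A(ix)|^2-(\EM|A(0)|^2)^2\bigr|=0.
$$
\item[(ii)] Under \emph{(H1)} and \emph{(H2)}, we have
$\E(\one_{\w\in\mathcal B}\,\mathcal M)\le0.385\,B\,\EM|A(0)|^2$.
\end{enumerate}
\end{Prop}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $Y$ as in the proposition, and take $\delta=\theta/2$, $c=Y^{-2}$ and
$X=T^d$. Stirling's formula gives $\gamma_\w'/\gamma_\w=-2d\log T+O_\pi(1)$
for $\w\in\Omega(H)$, and (H1) follows from this and the convexity bound.

The parameters $t_v$ and (for complex $v$) $m_v$ of the normalized characters
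form a lattice in a real vector space of dimension $d-1$. Give $\w$ probability
proportional to $w_1(\w)$, a fixed smooth function of its parameters divided by
$H$. We choose it supported on $\Omega(H)$, with $0\le w_1\le1$ and
$\sum w_1(\w)\ge0.99\,\#\Omega(H)$.

Let $\m\ne\n$ have norm at most $X^{1-\theta}$. Poisson summation on the group
of unramified characters gives, for every $j>d$,
$$
\E\,\xi(\m)\overline{\xi(\n)}\ll_{K,j}\sum_y(1+H|y|)^{-j},
$$
where $y$ runs over the elements of $K\otimes\R$ whose exponential is a
generator $\alpha\in K$ of $\m\n^{-1}$. These $y$, if there are any, form a
coset of a fixed discrete subgroup. Since $\alpha-1$ is a non-zero element of
$\n^{-1}$, its norm is at least $1/\N\n$ in absolute value. Hence
$|y|\gg_KT^{\theta-1}$ and $H|y|\gg_KT^{\theta/2}$. The sum is thus smaller
than any power of $T$, and
\begin{equation}\label{eq:orth}
\E|g(0)|^2=(1+o(1))\EM|g(0)|^2\qquad(T\to\infty),
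\end{equation}
uniformly for $g$ of length $1-\theta$. In particular (H2) holds with $B=1.01$.

Since $A(ix)A(ix')$ has length $0.98$, \eqref{eq:orth} and
Proposition~\ref{prop:main}(i) show that $J^{-1}\sum_{j\le J}|A(ijx_0)|^2$ is
arbitrarily close to $\EM|A(0)|^2$ in mean square, once $J$, $x_0$ and then $T$
are large. Translating $t$ by $O(1/\log X)$ changes its law by $o(1)$ in total
variation, and the fourth moments of $A$ are bounded. Hence, for bounded $x$,
$\E(\one_{\w\in\mathcal B}|A(ix)|^2)$ is independent of $x$ up to $o(1)$. It
follows that
$$
\E(\one_{\w\in\mathcal B}\,\mathcal M)=\PP(\w\in\mathcal B)\,\EM|A(0)|^2+o(1).
$$
By Proposition~\ref{prop:main}(ii), $\PP(\w\in\mathcal B)\le0.39$ for large
$T$. So $\mathcal B$ contains a proportion at most $0.39+0.01$ of $\Omega(H)$.
\qed

\subsection{Proof of Theorem~\ref{thm:GL4}}
Let $N_0$ be twice the conductor of $\pi$, and let $T=H$ and $M$ be constants,
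large in terms of $\pi$ and $Y$. Put $X=Q^2$. Let $\w$ range over the primitive
characters of conductor $q\in(Q,MQ]$ with $(q,N_0)=1$, with probability
proportional to $1/(q\varphi(q))$. The conductor of $\pi\otimes\w$ is
$\asymp X^2$, so (H1) holds.

Let $\kappa$ be the density of the pairs $(a,q)\in\Z^2$ with $(q,aN_0)=1$. For
odd $q$ the number of primitive characters is at least $0.6601\,\varphi(q)^2/q$,
because $\prod_{p>2}(1-(p-1)^{-2})>0.6601$. The total weight is therefore at
least $0.66\,\kappa\log M$ for large $Q$. The usual passage to additive
characters by Gauss sums gives
$$
\sum_q\frac1{q\varphi(q)}\sum_\w\Bigl|\sum_nu_n\w(n)\Bigr|^2
\le\int_{\R/\Z}|f|^2\,d\mu,\qquad f(\alpha)=\sum_nu_ne^{2\pi in\alpha},
$$
where $\mu$ puts mass $q^{-2}$ at each reduced fraction $a/q$ with $q$ in our
range.

We claim that $\mu(I)\le1.1\,\kappa\tau\log M$ for every interval $I$ of length
$\tau=Q^{\theta-2}$. Let $n(x)$ count the pairs with $(q,aN_0)=1$ in the
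triangle $0<q\le x$, $a/q\in I$, which has area $\tau x^2/2$. The spacing of
fractions gives $n(x)\le2\tau x^2$ for $x\ge Q$. Map the triangle for $x=1$
linearly onto a fixed triangle, and let $\nu$ be the second successive minimum
of the image of $\Z^2$. If $x/\nu$ is small, then the lattice points in the
triangle lie on a line through the origin, so $n(x)\le1$. If $x/\nu$ is large,
then they are equidistributed to any fixed modulus, and sieving by a bounded
number of primes gives $n(x)\le1.05\,\kappa\tau x^2/2$. Thus
$$
\mu(I)\le\frac{n(MQ)}{(MQ)^2}+2\int_Q^{MQ}n(x)\frac{dx}{x^3}
\le\tau\bigl(1.05\,\kappa\log M+O_{N_0}(1)\bigr),
$$
which proves the claim. Now integrate Gallagher's inequality
$|f(\alpha)|^2\le\int_\alpha^{\alpha+\tau}(\tau^{-1}|f|^2+2|ff'|)$ against
$\mu$. Since $\tau X^{1-\theta}\to0$, we obtain (H2) with $B=1.7$.

The polynomial $A$ is supported on integers $n\le Q^{0.98}$ with no prime factor
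up to $X^\theta$. For such $n$ we have $\E|\w(n)|^2=1+o(1)$. For $m\ne n$, the
sum of $\w(m)\overline{\w(n)}$ over primitive $\w$ modulo $q$ is at most
$(q,m-n)$ in modulus, so $\E\,\w(m)\overline{\w(n)}\ll Q^{-0.99}$. Hence
$\E\mathcal M=(1+o(1))\EM|A(0)|^2$, and Proposition~\ref{prop:main}(ii) gives
$\E(\one_{\w\notin\mathcal B}\,\mathcal M)\ge\frac13\EM|A(0)|^2$. As
$\E\mathcal M^2\ll_Y1$, it follows that $\PP(\w\notin\mathcal B)\gg1$. The
squares of the probabilities of the individual characters sum to $O(Q^{-2})$,
so by Cauchy--Schwarz there are $\gg Q^2$ characters outside $\mathcal B$.
Replacing $Q$ by $Q/M$ completes the proof. \qed

\section{Proof of Proposition~\ref{prop:main}}
Throughout this section $X$ is sufficiently large in terms of $\pi$ and $Y$.
With this understood, implied constants do not depend on $\pi$, $K$ or $Y$, and
$o(1)$ refers to $Y\to\infty$. We write $\|g\|_r=(\E|g|^r)^{1/r}$.

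Write $\log L(s+\frac12,\pi)=\sum_{\p,j}a(\p^j)\N\p^{-js}$. We need the
following known facts:
\begin{equation}\label{eq:coeff}
|a(\p^j)|\le4\N\p^{-j/17},\qquad
\sum_\p|a(\p^j)|^2\log\N\p<\infty\ \ (j\ge2),\qquad
\sum_{\N\p\le x}|a(\p)|^2\log\N\p\sim\log x.
\end{equation}
The first follows from \cite{LRS,MS}. The second follows from Hypothesis~H,
which holds for $\GL_2$ by the bound $7/64$ of \cite{BB}, and for $\GL_4$ over
$\Q$ by \cite{Kim}. The third then follows from the simple pole of
$L(s,\pi\times\tilde\pi)$ and Karamata's Tauberian theorem. This is where
cuspidality enters. By partial summation,
$\sum_\p|a(\p)|^2u(k_\p)\to\int u(k)\,dk/k$ as $X\to\infty$, for piecewise
continuous $u$ that decay exponentially at $\infty$ and like a positive power
at $0$.

Consider a sum $g=\sum a(\n)u_\n\xi(\n)$ over prime powers $\n=\p^j$, whose part
with $j<20$ has length at most $(1-\theta)/m$. For each such $j$ we apply (H2)
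to the $m$th power, together with the bound
$\EM|\sum b_\p\xi(\p)^j|^{2m}\le m!\,(\sum|b_\p|^2)^m$. This gives
\begin{equation}\label{eq:moments}
\|g\|_{2m}\ll\sqrt m\,\Bigl(\sum|a(\n)u_\n|^2\Bigr)^{1/2}
+\sum_{j\ge20}\sum_\p|a(\p^j)u_{\p^j}|.
\end{equation}
The last sum converges by \eqref{eq:coeff}, and it will always be negligible.

Let $S[u]=\sum a(\n)u(k_\n)\xi(\n)$, summed over the powers of primes with
$k_\p>\theta$. The contribution of any one prime tends to $0$ uniformly as
$X\to\infty$. Expanding each local factor to second order, we obtain
\begin{equation}\label{eq:exp}
\lim_{X\to\infty}\EM\,e^{S[u]}\,\overline{e^{S[v]}}
=\exp\int_\theta^\infty u(k)\overline{v(k)}\,\frac{dk}k
\end{equation}
for piecewise continuous, exponentially decaying $u,v$. The expectation is
bounded in terms of $Y$ and a majorant for $|u|+|v|$. We may therefore integrate
\eqref{eq:exp} over parameters, and differentiate it with respect to holomorphic
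ones.

Let $S_{b,b'}(z)$ be the part of the Dirichlet series of $\log Z$ with
frequencies in $(b,b']$, and put $S=S_{\theta,1-\theta}$. Let $R$ and $R_2$ be
the truncations to length $1-\theta$ of the Dirichlet series of $Z$ and
$Z'^2/Z$. The series of $e^S$ and $Z$ agree up to frequency $1-\theta$, so
\begin{equation}\label{eq:Aint}
A(z)=\int_\R\phi(v)\bigl(e^S(S'+2)^2\bigr)(z+iv)\,dv
=\int_\R\phi(v)(R_2+4R'+4R)(z+iv)\,dv.
\end{equation}
Put $Y_0=e^{-\gamma_0}Y$, where $\gamma_0$ is Euler's constant.

\begin{Lem}\label{lem:second}
Let $q$ be a fixed real polynomial in one variable, and write
$Zq(\ell)=\sum u_\n\xi(\n)e^{-k_\n z}$. For fixed $\alpha>0$ we have
$\sum_{k_\n\le\alpha}|u_\n|^2=(I_q(\alpha)+o(1))Y_0$, where $I_q$ is a
polynomial function. Moreover, $I_q(1)=\frac{107}{120}$ for $q=\ell(\ell+2)$,
and $I_q(0.48)>4.67$ for $q=(\ell+2)^2$.
\end{Lem}
\begin{proof}
For $\sigma>0$ we have
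$$
\int_\theta^\infty(1-y_1k)(1-y_2k)e^{-\sigma k}\frac{dk}k
=\log\frac{Y_0}\sigma-\frac{y_1+y_2}\sigma+\frac{y_1y_2}{\sigma^2}+o(1),
$$
locally uniformly in $y_1,y_2$. Insert this in \eqref{eq:exp} and apply
$q(\partial_{y_1})q(\partial_{y_2})$ at the origin. The result is
$$
Y_0^{-1}\sum_\n|u_\n|^2e^{-\sigma k_\n}
=\sum_{j\ge0}\frac{q^{(j)}(-1/\sigma)^2}{j!\,\sigma^{2j+1}}+o(1).
$$
By the continuity theorem for Laplace transforms, the first assertion holds,
with $I_q$ obtained by replacing each $\sigma^{-j}$ by $\alpha^j/j!$. For the
two stated choices of $q$, the right-hand sides are
$$
8\sigma^{-3}-12\sigma^{-4}+7\sigma^{-5}\quad\text{and}\quad
16\sigma^{-1}-32\sigma^{-2}+40\sigma^{-3}-24\sigma^{-4}+7\sigma^{-5}.
$$
So $I_q(\alpha)$ is $\frac43\alpha^3-\frac12\alpha^4+\frac7{120}\alpha^5$ and
$16\alpha-16\alpha^2+\frac{20}3\alpha^3-\alpha^4+\frac7{120}\alpha^5$,
respectively.
\end{proof}

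In particular,
\begin{equation}\label{eq:Alower}
4.67\,Y_0\le\EM|A(0)|^2\ll Y.
\end{equation}
By \eqref{eq:exp} and \eqref{eq:Aint}, the limit of $\EM|A(0)A(ix)|^2$ is a
fourfold integral, against copies of $\phi$, of derivatives of expressions
$$
\exp\int_\theta^{1-\theta}(u_1+e^{-ikx}u_2)\overline{(v_1+e^{-ikx}v_2)}\,
\frac{dk}k,
$$
with $u_j,v_j$ bounded and independent of $x$. This is $O_Y(1)$, and the cross
terms tend to $0$ as $x\to\infty$ by the Riemann--Lebesgue lemma. This proves
part (i) of the proposition.

The next lemma says that the mean square of $A$ comes from very large values,
and that these are spread over many intervals of length $Y$. Its proof is the
truncated second moment argument from the theory of multiplicative chaos
(see \cite{Ber,Harper}). Exponentials of prime sums are replaced by polynomials
in the manner of \cite{RS}.

\begin{Lem}\label{lem:thick}
We have $\E\min(|A(ix)|,Y^{0.95})^2=o(Y)$ for $|x|\le Y$. For fixed $\eta>0$,
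every event $\mathcal E$ of probability $O(Y^{-\eta})$ satisfies
$\E(\one_{\mathcal E}\mathcal M)=o(Y)$.
\end{Lem}
\begin{proof}
Fix a small $\eps>0$, and put $h_b(x)=\Re S_{\theta,b}(ix)$ for
$\theta\le b\le Y^{-\eps}$. Let $r\in\{0,1,2\}$, $x,x_j\in[-Y,Y]$,
$\nu\in[-1,1]$ and $|y|\le2\log Y$. We claim that
\begin{equation}\label{eq:tilt}
\E\Bigl(\one_{\nu h_b(x)\ge y}\prod_{j=1}^r|A(ix_j)|^2\Bigr)\ll
e^{-2y}\exp\int_\theta^1\Bigl|\nu e^{-ikx}\one_{k\le b}
+\sum_{j=1}^re^{-ikx_j}\Bigr|^2\frac{dk}k.
\end{equation}
Put $g=\nu S_{\theta,b}(ix)-y$ and $n=\lceil\log^4Y\rceil$. Then
$$
\one_{\Re g\ge0}\le|1+g/n|^{2n}
\le\min\bigl(e^{2\Re g+|g|^2/n},e^{2|g|}\bigr)
\le3|e^g|^2+e^{-\log^2Y}\sum_{\zeta^4=1}|e^{5\zeta g}|.
$$
The polynomial $(1+g/n)^n\prod A(ix_j)$ has length at most $nb+0.98<1-\theta$,
so (H2) lets us pass to the model. By \eqref{eq:Aint},
$$
|A(ix_j)|^2\ll\sum_{\zeta^4=1}\int_\R|\phi(v)|\,|e^{S[u]}|^2\,dv,\qquad
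u(k)=(1-\zeta k)e^{-ik(x_j+v)}\one_{k\le1-\theta}.
$$
For $k\le1$ we have $u(k)=e^{-ikx_j}+O(\min(1,k+k|v|))$. This error changes the
exponent in \eqref{eq:exp} by $O(\log(2+|v|))$, which the decay of $\phi$
absorbs. Thus $3|e^g|^2$ contributes the right-hand side of \eqref{eq:tilt}.
The other terms contribute $e^{-\log^2Y}Y^{O(1)}$, which is smaller. This proves
the claim.

Taking $r=1$, $x_1=x$ and $\nu=\pm\eps$ gives
\begin{equation}\label{eq:barrier}
\E\bigl(\one_{|h_b(x)-\log bY|\ge\eps\log Y}\,|A(ix)|^2\bigr)\ll Y^{1-\eps^2}.
\end{equation}
Taking $r=0$, $\nu=1$ and $b=Y^{-\eps}$ gives
$\PP(h_b(x)\ge\log bY-\eps\log Y)\ll Y^{3\eps-1}$. With $\eps=0.01$, these two
bounds prove the first assertion.

For the second, take $1/\eps$ to be an integer greater than $5/\eta$. Let
$\chi(x)$ be the indicator of the event that $h_b(x)\le\log bY+\eps\log Y$ for
all $b\in\{Y^{-\eps},Y^{-2\eps},\ldots,Y^{-1}\}$. Let $\mathcal M_1$ be the mean
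of $\chi(x)|A(ix)|^2$ over $|x|\le Y$. By \eqref{eq:barrier},
$\E(\mathcal M-\mathcal M_1)=o(Y)$. Given $x,x'\in[-Y,Y]$, choose $b$ in this
set with $Y^{-\eps}\le b(1+|x-x'|)\le3$, so that
$\int_b^1\cos(k(x-x'))\,dk/k\le\eps\log Y+O(1)$. Then \eqref{eq:tilt} with
$r=2$ and $\nu=-1$ gives
$$
\E\bigl(\chi(x)|A(ix)A(ix')|^2\bigr)
\ll(bY)^2Y^{2\eps}\cdot bY\cdot b^{-2}Y^{2\eps}
\ll\frac{Y^{3+4\eps}}{1+|x-x'|}.
$$
Hence $\E\mathcal M_1^2\ll Y^{2+5\eps}$, and Cauchy--Schwarz gives
$\E(\one_{\mathcal E}\mathcal M_1)=o(Y)$.
\end{proof}

Next we introduce the accessible part of the approximate functional equation.
Convolving an indicator function with a rescaled Gevrey bump, we obtain an even
$\psi_1$, equal to $1$ on $[0,1-2\theta]$ and to $0$ on $[1-\theta,\infty)$,
with
$$
\psi_1(k)=\int_\R\phi_1(v)e^{-ikv}\,dv,\qquad
\phi_1(v)\ll(1+|v|)^{-1}\exp(-|v/Y|^{3/4}).
$$
Let $V$ be the Dirichlet series of $L$ with the weights $\psi_1(k_\n)$ inserted,
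and put
$$
L_0=V+\gamma\tilde V,\qquad\Psi(z)=(1+|z|)^2\exp(4|z/Y|^{2/3}).
$$
Statements about $L_0$ refer to $|z|\le20Y\log X$. In that range (H1) gives
$|\gamma(z)|=e^{-2\Re z+O(\theta|\Re z|)}$, with implied constant $1$.

\begin{Lem}\label{lem:good}
For each $\eps\in(0,0.01]$ there is $c_1>0$ such that the following hold outside
an event of probability $O(Y^{-c_1})$.
\begin{enumerate}
\item[(a)] $|P(0)|\ge1/X$, and $|P'/P|\le Y^{-1}\log Y$ for $|z|\le20Y$.
\item[(b)] $R,R',R_2\ll Y^{0.52}\Psi(z)(1+e^{-\Re z})$ for all $z$. For
$\Re z\ge0$,
$$
R'^2-RR_2\ll Y^2\Psi(z)e^{-(1-2\theta)\Re z},\qquad
L_0-PR\ll|P(0)|Y^{0.52}\Psi(z)e^{-(1-2\theta)\Re z}.
$$
\item[(c)] In the sector $\Re z\ge\max(0.7\log Y,|\Im z|)$ we have
$R=(1+o(1))e^S$ and $\bigl|\log|L_0(z)/P(0)|\bigr|\le3\eps|z|$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $m=\lceil\log Y\rceil$. By \eqref{eq:moments},
$\|\log P(0)\|_2^2\ll\log\log X$, and $\|(P'/P)(z)\|_{2m}\ll\sqrt m/Y$ for
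$\Re z\ge-21Y$. Cauchy's formula and Markov's inequality give (a).

Since $|e^{-ikx}-1|\le2|kx|^{1/20}$, we also have
$\|\log P(ix)-\log P(0)\|_{2m}\ll\sqrt m\,|x/Y|^{1/20}$ for all real $x$.
Together with the bound for $P'/P$, this shows that the supremum of
$|\log P(ix)-\log P(0)|$ over $|x-nY|\le Y$ has norm
$O(\sqrt m(1+|n|)^{1/20})$. On that interval,
$\eps\log Y+|x/Y|^{2/3}\gg_\eps m^{3/4}(1+|n|)^{1/6}$. We apply Markov's
inequality, sum over $n\in\Z$ and take Poisson integrals. Outside probability
$O(1/Y)$, we find that
\begin{equation}\label{eq:P}
|\log P(z)-\log P(0)|\le\eps\log Y+2|z/Y|^{2/3}\qquad(\Re z\ge0).
\end{equation}

If a random function on $\R$ satisfies $\|g(x)\|_2,\|g'(x)\|_2\le C$ for all
$x$, then Sobolev's inequality on unit intervals gives
$\|\sup_x|g(x)|/(1+|x|)\|_2\ll C$. By (H2) and Lemma~\ref{lem:second}, this
applies with $C\ll Y^{1/2}\log Y$ to $R(ix)$, $R'(ix)$, $R_2(ix)$ and
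$$
\int_\R|\phi_1(v)|e^{2|v/Y|^{2/3}}|R(ix+iv)|\,dv.
$$
It applies with $C\ll1$ to $S'(ix)$. So outside probability $O(Y^{-0.01})$, the
first four functions are at most $Y^{0.51}(1+|x|)$, and
$|S'(ix)|\le Y^{0.01}(1+|x|)$. Since $V(z)=\int\phi_1(v)(PR)(z+iv)\,dv$, it
follows from \eqref{eq:P} that $|V(ix)|$ and $|(PR)(ix)|$ are at most
$|P(0)|Y^{0.52}(1+|x|)e^{2|x/Y|^{2/3}}$.

Suppose that $g(z)e^{\alpha z}$ is holomorphic and bounded for $\Re z\ge0$, and
that $|g(ix)|\le C(1+|x|)^2e^{2|x/Y|^{2/3}}$. The maximum principle for
$g(z)e^{\alpha z}(1+z)^{-2}e^{-4(z/Y)^{2/3}}$ gives
$g(z)\ll C\Psi(z)e^{-\alpha\Re z}$. We apply this with $\alpha=0$ to $R,R',R_2$,
and with $\alpha=\theta-1$ to their reflections and to $\tilde V$. We apply it
with $\alpha=1-2\theta$ to $V-PR$, $R'^2-RR_2$ and $R'-S'R$, which have no
smaller frequencies. This proves (b), and also
\begin{equation}\label{eq:ODE}
R'-S'R\ll Y^{0.52}\Psi(z)e^{-(1-2\theta)\Re z}\qquad(\Re z\ge0).
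\end{equation}

For (c), we first show that $|S(z)|\le\eps|z|$ in the sector. Put
$r=0.7\log Y$. If a polynomial $g$ has all frequencies at least $\alpha\ge0$,
then the Poisson formula gives, in the sector,
$$
g(z)\ll\frac{|z|}re^{-\alpha r}g^*,\qquad
g^*=\int_\R\frac{r|g(ix)|}{r^2+x^2}\,dx.
$$
Let $b_j=2^{-j}(1-\theta)$, and choose $J$ with $2^J\asymp\eps_1\log Y$, where
$\eps_1$ is small in terms of $\eps$. For $g=S_{b_{j+1},b_j}$ with $j<J$,
\eqref{eq:moments} gives $\|g^*\|_{2^{j+1}}\ll2^{j/2}$. So
$e^{-b_{j+1}r}g^*\ll2^{j/2}$ outside probability $e^{-(1-\theta)r}$, and these
blocks contribute $O(2^{J/2}|z|/r)=o(|z|)$ in total. For $g=S_{\theta,b_J}$ we
have $\|g^*\|_{2^{J+1}}\ll\sqrt{\eps_1}\,r$, so $g^*\ll\sqrt{\eps_1}\,r$ outside
probability $\exp(-2^J)$. This proves the bound for $S$.

By \eqref{eq:ODE}, $(Re^{-S})'\ll Y^{0.52}e^{-0.9\Re z}$ in the sector.
Integrating from $+\infty$ gives $Re^{-S}=1+O(Y^{-0.1})$. Then (b) and
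\eqref{eq:P} give $L_0=(1+O(Y^{-0.1}))Pe^S$, and (c) follows.
\end{proof}

We have no mean value estimate for $L-L_0$, and will control it by the next two
lemmas. The first is a variant of Cartan's lemma.

\begin{Lem}\label{lem:slope}
Let $W$ be holomorphic on $|z|\le20\varrho$, with $|\tilde W|=|W|\le e^n$ and
$n\ge1$, and let $\nu>0$. For all $x\in[-\varrho,\varrho]$ outside a set of
measure $O(n/\nu)$,
$$
|W(ix+z)|\le\max(|W(ix)|,e^{-n})\,e^{\nu|z|}\qquad(|z|\le\varrho).
$$
\end{Lem}
\begin{proof}
We may assume that $\nu\varrho/n$ is large, that $|W|\ge e^{-n}$ somewhere in
$|z|\le2\varrho$, and by symmetry that $\Re z\ge0$. By Jensen's formula and
Landau's lemma \cite[\S3.9]{Tit}, $W=pe^g$ on $|z|\le2\varrho$, where $p$ is an
ordinary polynomial of degree $O(n)$ and $g'\ll n/\varrho$. Form $p_1$ from $p$
by reflecting in the imaginary axis those zeros that lie to its right. Then
$|p_1|=|p|$ on the axis, and $|p(ix+z)|\le|p_1(ix+z+|z|)|$. Hence
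$$
\log|W(ix+z)/W(ix)|\le2|z|\sup_{|\Im\zeta|\le\Re\zeta}
|(p_1'/p_1)(ix+\zeta)|+O(n|z|/\varrho).
$$
In the right half-plane, $p_1'/p_1$ is the Cauchy integral of a positive measure
of mass $O(n)$ on the axis. Its non-tangential maximal function therefore
exceeds $\nu/4$ only on a set of measure $O(n/\nu)$
\cite[Chapters I and III]{Garnett}.
\end{proof}

\begin{Lem}\label{lem:cross}
There is an absolute $c_0>0$ with the following property. Let $r\ge1/c_0$, and
let $G$ be holomorphic on $|z|\le r$, with $|G|\le e^{c_0r}$ there and
$|G(z_0)|\ge e^{-c_0r}$ for some $|z_0|\le r/10$. Then $1+e^{-z}G(z)$ has at
least $c_0r$ simple zeros in $|z|<r$.
\end{Lem}
\begin{proof}
Otherwise take a sequence of counterexamples with $c_0\to0$. A sequence of
subharmonic functions on a disc that is locally bounded above either tends to
$-\infty$ locally uniformly or has a subsequence converging in
$L^1_{\mathrm{loc}}$ to a subharmonic function \cite[Theorem~4.1.9]{Hor}. In the
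latter case the Riesz measures converge weakly. By the sub-mean value
inequality at $z_0$ and the maximum principle, $r^{-1}\log|G(r\zeta)|\to0$ in
$L^1_{\mathrm{loc}}$ on $|\zeta|<1$. The identity
$$
G(z_0)=e^{-r/10}G(z_0+r/10)+\int_0^{r/10}e^{-y}(G-G')(z_0+y)\,dy
$$
shows that $|G-G'|\ge\frac12e^{-c_0r}$ somewhere in $|z|\le r/5$. Also
$|G-G'|\le2e^{c_0r}$ for $|z|\le r-1$. So the same convergence holds for $G-G'$,
which therefore has $o(r)$ zeros in $|z|\le r/2$.

On the other hand, $r^{-1}\log|1+e^{-r\zeta}G(r\zeta)|$ tends to
$\max(0,-\Re\zeta)$ in measure, and hence in $L^1_{\mathrm{loc}}$. Thus
$1+e^{-z}G$ has $\sim r/2\pi$ zeros in $|z|\le r/2$. A zero of order $j\ge2$ is
a zero of $G-G'$ of order $j-1\ge j/2$. So all but $o(r)$ of the zeros are
simple, which is a contradiction.
\end{proof}

\begin{Lem}\label{lem:W}
There is an absolute $c_2\in(0,0.01]$ such that the following holds for each
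fixed $\eta\in(0,c_2]$. Outside an event of probability $O(Y^{-\eta})$, if
$\w\in\mathcal B$ then \emph{(a)--(c)} of Lemma~\ref{lem:good} hold,
$|Z(0)|\le Y^{0.85}$, and
\begin{equation}\label{eq:ZR}
|Z-R|\le\exp\bigl(O(Y^\eta)-\Re z\bigr)\qquad(\Re z\ge0,\ |z|\le20Y).
\end{equation}
\end{Lem}
\begin{proof}
Apply Lemma~\ref{lem:good} with $\eps$ small in terms of $c_0$, and put
$c_2=\min(c_1,0.01)$. Let $W=\gamma^{-1/2}(L-L_0)$. As a function of $s$, it is
holomorphic in the rectangle of (H1) and does not depend on $t$. The functional
equation gives $|\tilde W|=|W|$. For $\sigma=\Re s\in[\frac12,\frac12+20Y]$,
trivial estimates and (H1) give
$$
|L-V|\le X^{O(1)-\sigma},\qquad|\tilde V|\le X^{O(1)+\sigma},\qquad
|\gamma|=X^{O(1)-2\sigma}.
$$
Hence $|W|\le X^C$ in the rectangle, for an absolute $C\ge1$.

Cover the range of $t$ by intervals of length $2Y$, and apply
Lemma~\ref{lem:slope} to each, with $\varrho=Y\log X$, $n=C\log X$ and
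$\nu=Y^{\eta-1}$. Outside probability $O(Y^{-\eta})$ we obtain
\begin{equation}\label{eq:Wslope}
|W(z)|\le|P(0)|\exp(h+Y^{\eta-1}|z|)\quad(|z|\le Y\log X),\qquad
h=\log\frac{\max(|W(0)|,X^{-C})}{|P(0)|}.
\end{equation}
Note that $h\le(C+1)\log X$.

Suppose that $h\ge0.8\log Y$. Then the maximum in \eqref{eq:Wslope} is $|W(0)|$.
On $|z|\le2h$, the function $u=\log|W/W(0)|$ is at most $\eps h$ and has
non-negative mean. So $u\ge-O(\eps h)$ somewhere in $|z-h|\le h/100$. The disc
$|z-h|\le h/10$ lies in the sector of Lemma~\ref{lem:good}(c). Hence, for
$|z|\le h/10$,
$$
(L/L_0)(h+z)=1+e^{-z}G(z),\qquad\log|G(z)|=u(h+z)+O(\eps h),
$$
where $G(z)=e^z(\gamma^{1/2}W/L_0)(h+z)$. By Lemma~\ref{lem:cross},
$\Lambda(s,\pi\otimes\w)$ has $\gg h$ simple zeros with ordinate within
$h/\log X$ of $t$. By the Hardy--Littlewood maximal inequality for the counting
measure of these ordinates, such $t$ form a set of measure
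$O(N^s(T,H;\pi\otimes\w)/\log X)$. For $\w\in\mathcal B$ this set has
probability $O(Y^{-2})$.

We may thus assume that $h<0.8\log Y$. Since
$P(Z-R)=(L_0-PR)+\gamma^{1/2}W$, the lemma follows from \eqref{eq:Wslope} and
Lemma~\ref{lem:good}(a),(b).
\end{proof}

Now fix $\eta=c_2/10$. Let $\mathcal G$ be the event that $\w\in\mathcal B$, the
conclusions of Lemma~\ref{lem:W} hold, and in addition:
\begin{itemize}
\item $|S(Y)|\le Y^\eta$;
\item $L$ has no simple zero in $|z|\le20Y$;
\item $|Z(ix)|$, $|R'(ix)|$ and $|R_2(ix)|$ are at most $Y^{0.85}$ for all
$x\in[-3Y,3Y]$ outside a set of measure $Y^{1-5\eta}$.
\end{itemize}
The first condition is controlled by $\|S(Y)\|_2\ll1$, and the second by the
definition of $\mathcal B$. For the third we use Lemma~\ref{lem:second}, and
Lemma~\ref{lem:W} with exponent $c_2$ at the point $t+x/\log X$, whose law is
within $O(1/\log X)$ of that of $t$. For $\w\in\mathcal B$ each $x$ is then
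exceptional with total probability $O(Y^{-10\eta})$, and Markov's inequality
applies. Altogether,
\begin{equation}\label{eq:G}
\PP(\w\in\mathcal B\text{ and }\mathcal G\text{ fails})\ll Y^{-\eta}.
\end{equation}
Put
$$
\gamma_1=\gamma\tilde P/P,\qquad\beta=-\gamma_1'/\gamma_1,\qquad
U=R_2+\beta R',\qquad Y_1=Y+\sqrt Y.
$$
On $\mathcal G$ we have $\beta=2+O(Y^{-1}\log Y)$ for $|z|\le20Y$.

\begin{Lem}\label{lem:local}
On the event $\mathcal G$,
$$
\int_{-Y}^Y\max(|A(ix)|-Y^{0.95},0)^2\,dx
\le(1+o(1))\int_{-Y_1}^{Y_1}|(U+\gamma_1\tilde U)(ix)|^2\,dx.
$$
\end{Lem}
\begin{proof}
Let $E$ denote a quantity $\exp(O(Y^\eta))$, not always the same. On
$|z|\le20Y$ we have
$$
Z=\gamma_1\tilde Z,\qquad\gamma_1\tilde\gamma_1=1,\qquad
|\gamma_1|=Y^{O(1)}e^{-2\Re z},\qquad\ell+\tilde\ell=-\beta.
$$
There are no simple zeros in this disc, so $D=Z'^2/Z$ is holomorphic there. So
are
$$
\Phi=D+\beta Z'=-Z\ell\tilde\ell\qquad\text{and}\qquad
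\Delta=\gamma_1^{-1/2}(\Phi-U-\gamma_1\tilde U).
$$
Since $\Phi=\gamma_1\tilde\Phi$, we have $|\tilde\Delta|=|\Delta|$.

We first bound $\Delta$ crudely. By \eqref{eq:ZR}, Lemma~\ref{lem:good}(b) and
the functional equation, $|Z|\le E$ and $|Z-R|\le Ee^{-\Re z}$ for $\Re z\ge-1$.
By Cauchy's formula, $|Z'-R'|\le Ee^{-\Re z}$ on the half-disc
$\mathcal D=\{\Re z\ge0,\ |z|\le10Y\}$. Thus, on $\mathcal D$,
$$
Z(D-R_2)=R'^2-RR_2+O(Ee^{-\Re z})\ll Ee^{-\Re z},
$$
and so $|\Delta|\le E(1+1/|Z|)$. By Lemma~\ref{lem:good}(c) and the bound for
$S(Y)$, we have $|Z(Y)|\ge1/E$. Map the right half of $|z|<20Y$ conformally onto
the unit disc, sending $Y$ to $0$. The derivative of this map is $\gg1/Y$ on
$\mathcal D$, so the sub-mean value inequality gives
$\iint_{\mathcal D}\bigl|\log|Z|\bigr|\ll Y^{2+\eta}$. By symmetry,
$\log^+|\Delta|$ has mean $O(Y^\eta)$ on $|z|\le10Y$. Hence $|\Delta|\le E$ on
$|z|\le9Y$. Solving the definition of $\Delta$ for $D-R_2$, and using
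$F=D+4Z'+4Z$, we obtain
\begin{equation}\label{eq:Fapprox}
F-(R_2+4R'+4R)\ll Ee^{-\Re z}\qquad(\Re z\ge0,\ |z|\le9Y).
\end{equation}

Next we improve the bound on the axis. As $\log|Z|\le O(Y)$ on $|z|\le20Y$,
Landau's lemma centred at $Y$ gives $\ell=\sum_\rho(z-\rho)^{-1}+O(1)$ on
$|z|\le3Y$, with $O(Y)$ zeros $\rho$. Discard those $x\in[-3Y,3Y]$ within
$Y^{-0.01}$ of some $\Im\rho$. The integral of $|\ell(ix)|$ over the rest is
$O(Y\log Y)$. So $|\ell(ix)|\le Y^{0.02}$ outside a set of measure
$O(Y^{0.99})$. It follows that $|\Delta(ix)|\le Y^{0.9}$ for $x\in[-3Y,3Y]$
outside a set $\mathcal X$ of measure $O(Y^{1-5\eta})$.

Let $u=\log^+(Y^{-0.9}|\Delta|)$. The maximum principle on each half of
$|z|\le3Y$ gives
$$
u(z)\ll Y^\eta\Bigl(\frac{|\Re z|}Y
+\int_{\mathcal X}\frac{|\Re z|}{|z-ix|^2}\,dx\Bigr)
\qquad(|z|\le\tfrac52Y,\ \Re z\ne0).
$$
Averaging over discs of radius $Y^{1-2\eta}$ centred on the axis, we find that
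$u(ix)\ll Y^{-\eta}$ for $|x|\le2Y$. Therefore $|\Delta(ix)|\le2Y^{0.9}$ for
all $|x|\le2Y$.

On the axis $\Re\ell=-\beta/2$, so $|\ell+\beta|=|\ell|\ge\beta/2$ and
$|\ell+2|=(1+o(1))|\ell|$. Hence $|F|=(1+o(1))|\Phi|$. For $|x|\le Y_1$ we may
thus write $F(ix)=f_1(x)+f_2(x)$, where
$$
|f_1(x)|\le(1+o(1))|(U+\gamma_1\tilde U)(ix)|,\qquad|f_2(x)|\le3Y^{0.9}.
$$

Let $|x|\le Y$, and consider the second integral in \eqref{eq:Aint} at $z=ix$.
The range $|v|>\sqrt Y$ is negligible. In the remaining range we may replace
$R_2+4R'+4R$ by $F$. Indeed, on moving the integral of their difference to the
lower semicircle $|v|=\sqrt Y$, we see from \eqref{eq:phi} and
\eqref{eq:Fapprox} that it is $O(E\exp(-Y^{1/3}))$. Since $|F|\le E$ on the
axis, we can enlarge the range again, and we get
$$
A(ix)=\int_{-Y_1}^{Y_1}\phi(v-x)F(iv)\,dv+O(1)
=\int_{-Y_1}^{Y_1}\phi(v-x)f_1(v)\,dv+O(Y^{0.9}).
$$
The lemma follows from Plancherel's theorem, because $|\psi|\le1$.
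\end{proof}

It remains to take expectations. Fix a small $\eps>0$, and let $U_1$ be the
truncation of $R_2+2R'$ to length $1-\eps$. By (H2) and Lemma~\ref{lem:second},
on the imaginary axis we have
$$
\E|U_1|^2\le\bigl(\tfrac{107}{120}+o(1)\bigr)BY_0,\qquad
\E\bigl(\one_{\mathcal G}|U-U_1|^2\bigr)\ll(\eps+o(1))Y,
$$
and also $|U_1+\gamma_1\tilde U_1|^2=2|U_1|^2+2\Re(\overline{\gamma_1}U_1^2)$.

The function $e^{2ix}U_1(ix)^2$ is a combination of exponentials $e^{iyx}$ with
$2\eps\le y\le2$. So it has a primitive $g$ given by convolution with a Schwartz
function depending only on $\eps$, and $\E|g(x)|\ll_\eps Y$. On $\mathcal G$,
the function $e^{-2ix}\overline{\gamma_1(ix)}$ has modulus $1$ and derivative
$O(Y^{-1}\log Y)$. Integration by parts therefore gives
$$
\E\Bigl(\one_{\mathcal G}\Bigl|\int_{-Y_1}^{Y_1}
\overline{\gamma_1(ix)}U_1(ix)^2\,dx\Bigr|\Bigr)\ll_\eps Y\log Y=o(Y^2).
$$

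We now combine these estimates with Lemma~\ref{lem:local} and the first
assertion of Lemma~\ref{lem:thick}. By Minkowski's inequality,
$$
\E(\one_{\mathcal G}\mathcal M)
\le\bigl(\tfrac{107}{60}+O(\sqrt\eps)+o(1)\bigr)BY_0.
$$
By \eqref{eq:G} and the second assertion of Lemma~\ref{lem:thick}, the same
bound holds for $\E(\one_{\w\in\mathcal B}\,\mathcal M)$. Since
$\frac{107}{60}<0.385\cdot4.67$, part (ii) of Proposition~\ref{prop:main}
follows from \eqref{eq:Alower} on taking $\eps$ small and then $Y$ large. \qed

\end{document}
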